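\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theo}{\indent Theorem}[section]
\newtheorem{prop}[theo]{\indent Proposition}
\newtheorem{lemme}[theo]{\indent Lemma}
\newtheorem{cor}[theo]{\indent Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\newcommand{\KS}{\mathop{\rm KS}\nolimits}
\newcommand{\Sign}{\mathop{\rm Sign}\nolimits}
\newcommand{\Arf}{\mathop{\rm Arf}\nolimits}

\begin{document}

\title{Kirby--Siebenmann invariant of $4$-manifolds\\ with a continuous involution or circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{Keywords : topological $4$-manifold, wild involution, circle action.}
\footnotetext{AMS classification : 57M60, 57K40, 57S10.}}

{\bf Abstract :}

We compute the Kirby--Siebenmann invariant of a closed oriented $4$-manifold from the fixed point data of any orientation-preserving involution or circle action, without assuming local linearity. The main result is a congruence modulo $16$ which extends a theorem of Kwasik and Vogel (see \cite{KV1}). For a circle action, it expresses the invariant as a sum of Rokhlin invariants of Seifert homology spheres. This gives a positive answer to a question of Schultz for all actions with at most four orbit types near each fixed point, and reduces the remaining oriented case to a local question of Kwasik and Schultz (see \cite{Edm}, Problems 3 and 4).

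\section*{Introduction}

Let $X$ be a closed connected oriented topological manifold of dimension $4$. Its {\it Kirby--Siebenmann invariant} $\KS(X)\in\Z/2$ is the obstruction to smoothing $X\times\R$. An action of a compact Lie group on $X$ is {\it locally linear} if it is modelled on a linear action near each orbit. In this article, actions are only assumed to be continuous and effective. The fixed set $F$ of an orientation-preserving involution $T$ is still a disjoint union of points and surfaces, but the surfaces may be wild at every point. The self-intersection $F\circ F$ and the signature $\Sign(T)$ of the form $(\alpha,\beta)\mapsto\alpha\circ T_*\beta$ are nevertheless defined, since they are homological.

When $T$ is locally linear, the $G$-signature formula gives $\Sign(T)=F\circ F$, and Kwasik and Vogel proved that $\KS(X)=0$ (\cite{KV1}). Both equalities fail in general (see \cite{KV2} and \S4). This raises a first question : what remains of them for an arbitrary involution?

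A second question concerns the circle, which contains an involution. Does a closed $4$-manifold with a continuous circle action have trivial Kirby--Siebenmann invariant? It was asked by Schultz in Carlsson's problem list of 1990, and is Problem 4 in the survey of Edmonds (\cite{Edm}).

Locally linear circle actions were classified by Fintushel (\cite{Fin}). In the simply connected case, they exist only on connected sums of copies of $S^4$, $\pm\C P^2$ and $S^2\times S^2$. For continuous actions, the orbit space need not be a manifold, even where the action is free. Huck and Puppe (\cite{Huck}, \cite{HP}) proved that the intersection form still splits into forms of rank $1$ and $2$, under the following hypothesis :
\begin{center}
$(*)$ \quad every fixed point has an invariant neighbourhood with at most four orbit types.
\end{center}
Their result does not determine $\KS(X)$ when $X$ is not spin. For instance, it does not distinguish $\C P^2$ from the fake projective plane. Whether $(*)$ always holds is a question of Kwasik and Schultz (\cite{Edm}, Problem 3).

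We answer the first question by the congruence
$$\Sign(T)-F\circ F\equiv 8\KS(X)\pmod{16}$$
(see Theorem \ref{main}). For a circle action, we attach a Seifert homology sphere $\Sigma_x$ to each isolated fixed point $x$ and deduce that
$$\KS(X)=\sum_x\mu(\Sigma_x),$$
where $\mu$ is the Rokhlin invariant (see Theorem \ref{circle}). Both formulas hold without any local hypothesis. Under $(*)$, each $\Sigma_x$ is the $3$-sphere. Schultz's question then has a positive answer, and Fintushel's list of simply connected manifolds remains valid (see \S3.4). We do not answer Schultz's question completely : we do not decide whether $(*)$ can fail, and we do not treat non-orientable manifolds.

Wild isolated fixed points were studied in \cite{KV2} and \cite{KwS}, and congruences between Rokhlin invariants and signature defects are known for $3$-manifolds (see \cite{Kaw}). The new difficulty here comes from wild surfaces. The use of the form $\alpha\circ T_*\beta$ and of characteristic surfaces to obtain congruences goes back to Arnol'd and Rokhlin (\cite{Arn}, \cite{Rokh}).

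In \S1 we show that the transverse link of a fixed component is standard up to bordism, after one stabilisation. The congruence is stated and proved in \S2. Circle actions are treated in \S3, and \S4 gives some examples.\\

{\bf Notations :}

$TM$ : tangent microbundle of the topological manifold $M$.

$\sigma(M)$, $\alpha\circ\beta$ : signature and intersection form.

$H^*_G$, $w_i^G$ : cohomology and Stiefel--Whitney classes on the Borel construction of $G$. For the group generated by $T$, we write $H^*_T$ and $w_i^T$.

$\pi$ : projection to the quotient by an involution.

$\R_-$ : the real line with the involution $-1$.

{\bf All manifolds are topological.} We use freely topological transversality, which holds in all dimensions, and the fact that non-compact connected $4$-manifolds are smoothable (see \cite{KS} and \cite{FQ}, 9.5 and 8.2).

\section{Transverse links}

\subsection{Fixed sets and quotients}

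Let a cyclic group of order a power of the prime $p$ act non-trivially on $X$, preserving the orientation. By Smith theory, its fixed set is a $\Z/p$-cohomology manifold of even codimension, orientable if $p$ is odd (see \cite{Bor}, Chapter V). Cohomology manifolds of dimension at most $2$ are manifolds (see \cite{Bre}, V.16). The fixed set is therefore a finite disjoint union of points and closed surfaces.

Let $S$ be one of these surfaces and $N$ an open neighbourhood which retracts onto it. The orientation system $o$ of $S$ extends to $N$ by the retraction, and duality gives $H^2(N,N\setminus S;o)\cong H_2(S;o)=\Z$. The class $u_S$ dual to $[S]$ is the {\it Thom class} of $S$, and we set $S\circ S=\langle u_S|_S,[S]\rangle$. If $S$ has a normal bundle, this is its Euler number. For the fixed set $F$ of an involution, $F\circ F$ is the sum of these integers over the surfaces of $F$.

\begin{lemme}\label{quot}
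Let $T$ be an orientation-preserving involution of $X$, and $Y$ the complement in $X/T$ of the isolated fixed points. Then $Y$ is an oriented ANR homology $4$-manifold, and $Y\times\R^2$ is a manifold.
\end{lemme}

{\bf Proof :}

The quotient is a finite-dimensional ANR (see \cite{Oli}). Let $y$ be a point of a fixed surface. Denote by $\mathcal A$ the constant sheaf $\Z/2$ on $X/T$, and by $\mathcal B$ the extension by zero of its restriction to the complement of $F$. We have the Smith sequences
$$0\to\mathcal B\to\mathcal A\to\mathcal A_F\to0,\qquad 0\to\mathcal A\to\pi_*(\Z/2)\to\mathcal B\to0 .$$
Take cohomology with support in $y$. That of $\mathcal A_F$ is $\Z/2$ in degree $2$, and that of $\pi_*(\Z/2)$ is $\Z/2$ in degree $4$. Write $A^n$ and $B^n$ for the groups of $\mathcal A$ and $\mathcal B$.

Starting from degree $0$, we find $A^n=0$ for $n\le3$, and $B^3=\Z/2\subset A^4$. For $n\ge5$ we have $A^n\cong B^n\cong A^{n+1}$, so these groups vanish by finite dimensionality. Hence $A^4\cong B^4$ is a quotient of $\Z/2$. Thus $H^*(Y,Y\setminus y;\Z/2)$ is $\Z/2$, concentrated in degree $4$.

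By transfer, the map $H^*(Y,Y\setminus y;\Z)\to H^*(X,X\setminus y;\Z)$ is a rational isomorphism whose kernel is killed by $2$. So $H^*(Y,Y\setminus y;\Z)$ is $\Z$, concentrated in degree $4$, and $Y$ is a homology manifold. It is connected and has manifold points, so it has a resolution (\cite{Q1}). By the theorems of Daverman and Edwards, $Y\times\R^2$ is a manifold (see \cite{Dav}). It is oriented outside a closed subset of codimension $2$, hence oriented. $\square$

\subsection{Rokhlin's formula}

A $Pin^+$ structure on a bundle $\xi$ exists if and only if $w_2(\xi)=0$. A $Pin^-$ structure on $\xi$ is a spin structure on $\xi\oplus\det\xi$. The Brown invariant $\beta\in\Z/8$ is a bordism invariant of closed $Pin^-$ surfaces. It equals $\pm1$ on $\R P^2$ and $4\Arf$ on a spin surface (see \cite{KT}).

\begin{lemme}\label{rokh}
Let $Z$ be a closed oriented $4$-manifold, $r:Z\to S$ a map to a closed connected surface, and $\lambda$ a vector bundle on $S$. Suppose that $TZ\oplus r^*\lambda$ has a $Pin^+$ structure. A trivialisation of $\lambda$ near a point $d$ then gives a spin structure on a transverse fibre $\Phi$ over $d$. If $\Arf(\Phi)=0$, then $\sigma(Z)\equiv8\KS(Z)\pmod{16}$.
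\end{lemme}

{\bf Proof :}

We have $w_2(Z)=r^*w_2(\lambda)$. If $w_2(\lambda)=0$, then $Z$ is spin and this is Rokhlin's theorem for topological manifolds.

Otherwise $\Phi$ is an orientable characteristic surface with $\Phi\circ\Phi=0$. A $Pin$ structure on $\lambda|_{S\setminus d}$ gives a spin structure on $Z\setminus\Phi$. On the boundary $\Phi\times S^1$ of a tubular neighbourhood, it is the product of the structure of $\Phi$ and the non-bounding structure of $S^1$. So Rokhlin's quadratic form on $\Phi$ is the form of its spin structure. We conclude with the formula $\sigma(Z)-\Phi\circ\Phi\equiv8(\Arf(\Phi)+\KS(Z))\pmod{16}$ (see \cite{Rokh}, \cite{FK}, \cite{KT}). $\square$

\subsection{Transverse links}

Let $P$ be a $5$-manifold with an involution $T$, and $K$ a compact component of the fixed set. Suppose that $K$ is a locally flat submanifold of codimension $m+1$, with $m\in\{2,3\}$. The flattening charts are not assumed to be equivariant.

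A {\it coordinate system} along $K$ is a map $(q,\rho)$ from a compact neighbourhood of $K$ in $P/T$ to $K\times[0,\infty)$, such that $q$ is a retraction and $\rho^{-1}(0)=K$. Let $d\in K$ and let $\epsilon>0$ be small. After a small perturbation, $(q,\rho)$ is transverse to $(d,\epsilon)$. The preimage $\Lambda$ of this point is a closed $m$-manifold with trivialised normal bundle, called a {\it transverse link} of $K$ at $d$.

\begin{prop}\label{link}
The point $d$ has arbitrarily small open neighbourhoods $\Omega$ in $P/T$ such that $U=\Omega\setminus K$ has the following property. For every coordinate system and every small enough $\epsilon$, the link $\Lambda$ lies in $U$, and there exist :
\begin{itemize}
\item a compact manifold $C$ with $\partial C=\Lambda\sqcup\R P^m$ ;
\item a map $\varphi:C\to U$ which is the inclusion on $\Lambda$ and a homotopy equivalence on $\R P^m$ ;
\item a stable isomorphism $TC\cong\varphi^*TU$ extending the one given by the normal framing of $\Lambda$.
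\end{itemize}
\end{prop}

{\bf Proof :}

Since $K$ is locally flat, a neighbourhood of $K$ in $P/T$ is a manifold homotopically stratified space with two strata (\cite{Q2}, Corollary 1.6). Its open stratum has dimension $5$, so the teardrop neighbourhood theorem applies (\cite{HTWW}, Theorem 2.1). It provides an open neighbourhood $W$ of $K$ and a proper approximate fibration $p:W\setminus K\to K\times\R$. This map extends continuously by the identity $K\to K\times\{+\infty\}$, and the preimages of the neighbourhoods of $(d,+\infty)$ form a basis of neighbourhoods of $d$. Take $\Omega=p^{-1}(D\times(c,+\infty])$, where $D$ is an open cell around $d$. Then $p$ restricts to an approximate fibration $U\to\R^n$, with $n=5-m$.

The map $p$ defines a coordinate system. Since $K$ is an ANR, any two coordinate systems are homotopic through coordinate systems on a small neighbourhood of $K$. For small $\epsilon$, their links are therefore bordant in $U\times[0,1]$, with trivialised normal bundle. So we may assume that $\Lambda$ is a transverse fibre of $p$.

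The homotopy fibre of $p$ is the local homotopy link of $K$ in $P/T$. Hence $U$ is a finite-dimensional space with fundamental group $\Z/2$, whose universal cover has the homotopy type of $S^m$. There is thus a homotopy equivalence $h:U\to\R P^m$. As $p$ is an approximate fibration, the proper map $(h,p):U\to\R P^m\times\R^n$ is a homotopy equivalence over every open subset of $\R^n$. Its normal invariant
$$\nu\in[\R P^m,G/Top]=H^2(\R P^m;\Z/2)=\Z/2$$
is represented by the degree one normal map $h:\Lambda\to\R P^m$. It is enough to prove that $\nu=0$. Indeed, a normal bordism from this map to the identity, composed with a homotopy inverse of $h$, then gives $C$ and $\varphi$.

We use Novikov's splitting argument (\cite{Nov}). Embed $(S^1)^{n-1}\times\R$ as an open subset of $\R^n$, and multiply its preimage in $U$ by $\C P^2$. The resulting $9$-manifold has two tame ends. Each of them carries its whole homotopy type, with fundamental group $\Z/2\times\Z^{n-1}$. We have $\widetilde K_0(\Z[\Z/2\times\Z^j])=0$ for all $j$ (see \cite{BM}). By Siebenmann's theorem (\cite{Sie}, \cite{KS}), this manifold is therefore a product $W_1\times\R$, with $W_1$ closed and homotopy equivalent to $\R P^m\times\C P^2\times(S^1)^{n-1}$.

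Apply the same theorem to an infinite cyclic cover of $W_1$, and repeat. All the manifolds which are split have dimension at least $7$. We end with a homotopy equivalence of closed manifolds $W_n\to\R P^m\times\C P^2$, whose normal invariant is the pull-back of $\nu$.

By periodicity, the surgery obstruction of $\nu$ in $L_m(\Z/2,w_1(\R P^m))$ vanishes. But the non-zero element of $[\R P^m,G/Top]$ has non-zero obstruction. It is detected by the Kervaire invariant when $m=2$, and by the codimension one Kervaire invariant when $m=3$ (see \cite{Wall}, \S\S13B and 14D). Hence $\nu=0$. $\square$\\

A $Pin^-$ structure on $U$ pulls back to $C$, which gives the following corollary.

\begin{cor}\label{brown}
If $m=2$, then $\beta(\Lambda)=\pm1$ for every $Pin^-$ structure on $U$. $\square$
\end{cor}

\section{Continuous involutions}

\subsection{Main result : a congruence}

\begin{theo}\label{main}
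Let $T\neq{\rm id}$ be an orientation-preserving continuous involution of a closed connected oriented $4$-manifold $X$, with fixed set $F$. Then :
$$\Sign(T)-F\circ F\equiv8\KS(X)\pmod{16}.$$
\end{theo}

{\bf Proof :}

Set $\delta(X)=\Sign(T)-F\circ F-8\KS(X)\in\Z/16$. Call a component of $F$ {\it standard} if it has a neighbourhood which is a vector bundle over it, on which $T$ acts by $-1$.

Suppose first that all components are standard. Then $\Sign(T)=F\circ F$ (see \cite{Wall}, \S14B). Moreover $\KS(X)=0$, as in \cite{KV1} : the disc bundles are smooth, and their exterior is an unbranched double cover, so its relative invariant vanishes. Hence $\delta(X)=0$.

Now let $K$ be any component of $F$. A {\it completion} of $K$ is a closed oriented manifold with involution $Z=N_0\cup-N'$, where :
\begin{itemize}
\item $N_0$ is a compact invariant neighbourhood of $K$ in $X$, with bicollared boundary, such that $N_0\cap F=K$ ;
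\item $N'$ is a compact oriented manifold with involution, with the same boundary as $N_0$, all of whose fixed components are standard.
\end{itemize}
Let $X'$ be obtained from $X$ by replacing $N_0$ with $N'$. The three terms of $\delta$ are additive under gluing along closed $3$-manifolds on which the involution is free. So $\delta(X)=\delta(X')+\delta(Z)$. Propositions \ref{point} and \ref{surface} below show that every component has a completion with $\delta(Z)=0$. The theorem follows by induction on the number of non-standard components. $\square$\\

For a completion $Z$, put $\overline Z=Z/T$. By transfer, $\Sign(T|_Z)=2\sigma(\overline Z)-\sigma(Z)$. To prove $\delta(Z)=0$, it is thus enough to check that the fixed set of $Z$ has self-intersection zero and that
\begin{equation}\label{goal}
\sigma(\overline Z)\equiv0\pmod8,\qquad\sigma(Z)\equiv8\KS(Z)\pmod{16}.
\end{equation}

\subsection{Completion of an isolated point}

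\begin{prop}\label{point}
Every isolated fixed point $x$ has a completion $Z$ with $\delta(Z)=0$.
\end{prop}

{\bf Proof :}

Apply Proposition \ref{link} to $P=X\times S^1$ with the involution $T\times{\rm id}$, and to $K=x\times S^1$. Here $m=3$. Let $\rho\ge0$ be a function near $x$ in $X/T$, vanishing only at $x$, and smooth for some smoothing of a punctured neighbourhood. For a small regular value $\epsilon$, set $Y_0=\{\rho\le\epsilon\}$. Then $\Lambda=\partial Y_0\times d$ is a transverse link, and $(Y_0\setminus x)\times d\subset U$.

The manifold $U$ is spin, since $\R P^3$ is. Hence
$$Z^\circ=(Y_0\setminus x)\cup C\cup(\R P^3\times[0,\infty))$$
is a spin manifold. The double cover of $U$ induces a double cover of $Z^\circ$, which is $S^3$ over $\R P^3$. Adding a point at each of its two ends, we obtain a completion $Z$ with two fixed points. It is spin, so the second congruence of (\ref{goal}) holds.

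The lattice $L=H^2_c(Z^\circ;\Z)/{\rm Tors}$ is even, has signature $\sigma(\overline Z)$, and has dual $H^2(Z^\circ;\Z)/{\rm Tors}$. Each end of $Z^\circ$ is the quotient of the end of $\R^4$ by a free involution. It therefore has $H^1=0$ and $H^2=\Z/2$, and we get an exact sequence
$$0\to H^2_c(Z^\circ;\Z)\to H^2(Z^\circ;\Z)\to(\Z/2)^2\to H^3_c(Z^\circ;\Z)=H_1(Z^\circ;\Z).$$
The last map sends the generator of $H^2(\R P^3;\Z)$ to $[\R P^1]$, which is non-zero because the double cover detects it. So $L$ has index at most $2$ in its dual. Milgram's formula gives $\sigma(\overline Z)\equiv0$ or $\pm1\pmod8$.

On the other hand, every class $\alpha\in H_2(Z;\Z)$ is represented away from the fixed points, and $\alpha\circ T_*\alpha=\pi_*\alpha\circ\pi_*\alpha-\alpha\circ\alpha$ is even. The form $\alpha\circ T_*\beta$ is thus even and unimodular, so its signature $2\sigma(\overline Z)-\sigma(Z)$ is divisible by $8$. Hence $4$ divides $\sigma(\overline Z)$, and the first congruence of (\ref{goal}) follows. $\square$

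\subsection{Completion of a surface}

Let $S$ be a surface of $F$, with orientation system $o$, and let $e=S\circ S$.

\subsubsection{An equation for $X$ near $S$}

For a plane bundle $E$ with group $O(2)$, let $E^2$ be the plane bundle $E/\pm1$, and write $z\mapsto z^2$ for the projection $E\to E^2$. Plane bundles with orientation system $o$ are classified by their Euler class in $H^2(\,\cdot\,;o)$. The Euler class of $E^2$ is twice that of $E$.

\begin{lemme}\label{equation}
There exist an open neighbourhood $V$ of $S$ in $X/T$, a retraction $r:V\to S$, a plane bundle $E$ on $S$ with orientation system $o$ and Euler number $e$, and a section $w$ of $r^*E^2$, such that :
\begin{enumerate}
\item the zero set of $w$ is $S$, and its relative Euler class is dual to $[S]$ ;
\item $\pi^{-1}(V)$ is equivariantly homeomorphic over $V$ to $\{(y,z)\in r^*E\ |\ z^2=w(y)\}$ ;
\item $w_2(V\times\R^2)=r^*c$ for some $c\in H^2(S;\Z/2)$.
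\end{enumerate}
\end{lemme}

{\bf Proof :}

Both $X/T$ and $S$ are ANRs. So a retraction $r$ exists, and any cohomology class of $V$ becomes a pull-back by $r$ after shrinking $V$. With Lemma \ref{quot}, this gives 3.

Let $\bar u\in H^2(V,V\setminus S;o)$ be dual to $[S]$ in the homology manifold $V$. Since $\pi$ has degree $2$ and is injective on $S$, we have $\pi^*\bar u=2u_S$, so $\bar u$ takes the value $2e$ on $[S]$. The class $\bar u$ defines a plane bundle on $V$ with a unit section over $V\setminus S$. After shrinking $V$, this bundle is $r^*E^2$. Multiplying the section by a function which vanishes exactly on $S$, we obtain $w$ satisfying 1.

Let $a,a'\in H^1(V\setminus S;\Z/2)$ classify the cover $\pi$ and the cover by the square roots of $w$. The coboundary of $a'$ is the generator $\bar u$ of $H^2(V,V\setminus S;\Z/2)=\Z/2$. The coboundary of $a$ is also non-zero. Otherwise $a$ would extend to $V$, and $S$ would locally separate $X$. Hence $a-a'$ extends to $V$, and after shrinking it is the class of $r^*\ell$ for a real line bundle $\ell$ on $S$.

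Replace $E$ by $E\otimes\ell$, which does not change $E^2$. The two covers are now isomorphic over $V\setminus S$. The isomorphism extends continuously over $S$, because both spaces are proper over $V$ and have a single point above each point of $S$. $\square$

\subsubsection{Construction of the completion}

Choose a compact connected neighbourhood $Y_0\subset V$ of $S$, bounded by a smooth $3$-manifold of $V\setminus S$. By drilling out arcs of $Y_0\setminus S$, we may assume that $\partial Y_0$ is connected. Put $N_0=\pi^{-1}(Y_0)$. Rescale $w$ so that $|w|\le1$ on $Y_0$, with equality on the boundary. By Lemma \ref{equation}, the map
$$(r,w):(Y_0,\partial Y_0)\to(D(E^2),\partial D(E^2))$$
to the oriented total space of the disc bundle has degree one.

The space $Y_0\times\R^2$ is a manifold. Make its projection to $\R^2$ transverse to $0$, without changing it near the boundary, and discard the closed components of the preimage. We get a compact connected oriented $4$-manifold $Y'\subset Y_0\times\R^2$, with trivialised normal bundle and with $\partial Y'=\partial Y_0$.

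The composite $Y'\to Y_0\to D(E^2)$ has degree one, since it does on the boundary. By Hopf's theorem (see \cite{Eps}), it is homotopic relative to the boundary to a map $g$ which is a homeomorphism over a neighbourhood of a point $d$ of the zero section. We may also assume that $g$ is transverse to the zero section.

Let $N'\to Y'$ be the pull-back by $g$ of the branched cover $D(E)\to D(E^2)$. Then $\partial N'=\partial N_0$, and the components of the fixed set $S'=g^{-1}(S)$ are standard. The normal bundle of $S'$ in $N'$ is the pull-back of $E$ by a map of degree one, so $S'\circ S'=e$. Thus $Z=N_0\cup-N'$ is a completion of $S$ whose fixed set has self-intersection zero.

By means of $g$, the map $r$ extends to $\overline Z=Y_0\cup-Y'$, and we also write $r$ for its composite with $\pi$. Likewise $z$ extends to a section of $r^*E$ on $Z$. This section satisfies $z\circ T=-z$ and $|z|\le1$, and its zero set is $S\cup S'$.

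The stable tangent bundle of $\overline Z\times\R^2$ is pulled back from that of $Y_0\times\R^2$ by the folding map $\overline Z\to Y_0$, since $Y'$ has trivialised normal bundle. Therefore
\begin{equation}\label{w2}
w_2(\overline Z\times\R^2)=r^*c .
\end{equation}
Denote by $E_-$ the bundle $r^*E$ on $Z$, with $T$ acting by $-1$ in the fibres.

\begin{lemme}\label{equiv}
We have $w_2^T(TZ\oplus E_-)=r^*c$ in $H^2_T(Z;\Z/2)$.
\end{lemme}

{\bf Proof :}

Let $\kappa$ be the difference of the two classes. Outside the fixed set, we have $w_1^T(TZ)=0$, and $w_2^T(TZ)=r^*c$ by (\ref{w2}). There we also have $w_2^T(E_-)=0$, since $z$ is an equivariant section without zeros. So $\kappa$ vanishes outside the fixed set, and is a combination of the equivariant Thom classes of the fixed components.

At a point of $S'$, the representation $TZ\oplus E_-$ is $\R^2\oplus\R_-^4$, whose $w_2^T$ is zero. The Thom class of the component through this point restricts to the generator of $H^2_T({\rm pt};\Z/2)$. Hence $\kappa$ is a multiple of the Thom class of $S$.

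Now forget the action, and evaluate on a transverse fibre $\Phi$ of $r$. We have $w_2(Z)[\Phi]=\Phi\circ\Phi=0$, and classes pulled back by $r$ vanish on $\Phi$. So $\kappa[\Phi]=0$, whereas $S\circ\Phi=1$ modulo $2$. Thus $\kappa=0$. $\square$

\subsubsection{Computation of $\delta(Z)$}

\begin{prop}\label{surface}
The completion $Z$ of $S$ constructed above satisfies $\delta(Z)=0$.
\end{prop}

{\bf Proof :}

The intersection form of the homology manifold $\overline Z$ is unimodular. The class $c$ lifts to $H^2(S;\Z)$, and the pull-back of this lift has square zero. It is characteristic by (\ref{w2}) and Wu's formula. So $\sigma(\overline Z)\equiv0\pmod8$.

Let $E'$ be an oriented plane bundle on $S$ with $w_2(E')=c$, with the trivial action. By Lemma \ref{equiv}, the bundle $TZ\oplus E_-\oplus r^*E'$ has a $Pin^+$ structure on the Borel construction of $Z$. Trivialise $\lambda=E\oplus E'$ over an open disc $D$ around $d$. We obtain a spin structure on $TZ\oplus\R_-^2$ over the Borel construction of $r^{-1}(D)$, and hence one on a transverse fibre $\Phi$ over $d$. By Lemma \ref{rokh}, it remains to show that $\Arf(\Phi)=0$.

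Consider $P=Z\times\R_-$, whose fixed set is $(S\cup S')\times0$. If $B$ is an open ball of $Z$, then $B\setminus S$ is connected. By van Kampen's theorem, $(B\times(-\eta,\eta))\setminus(S\times0)$ is then simply connected. So $S$ is locally $1$-co-connected and of codimension $3$ in the $5$-manifold $P$. This implies that it is locally flat in $P$ (see \cite{DV}, Chapter 5), and \S1.3 applies with $m=2$.

Let $O$ be the quotient of the free part of $r^{-1}(D)\times\R_-$. It maps to the Borel construction of $r^{-1}(D)$. Its tangent bundle is induced by $TZ\oplus\R_-$, and its determinant by $\R_-$. So $O$ has a $Pin^-$ structure, which restricts on $r^{-1}(D)\times\{1\}$ to the spin structure above.

Put $\rho(y,t)=\max(|t|,\frac12|z(y)|)$. This is a proper function on $P/T$ with zero set $S\cup S'$, and its level $\rho=1$ is a copy of $Z$. For small $\epsilon$, a transverse preimage of $\{d\}\times[\epsilon,1]$ under $(r,\rho)$ is a compact $Pin^-$ $3$-manifold in $O$. Its boundary has three parts :
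\begin{itemize}
\item the fibre $\Phi$, at the level $\rho=1$ ;
\item a transverse link $\Lambda$ of $S$ at $d$ ;
\item a copy of $\R P^2$, near the unique point of $S'$ above $d$.
\end{itemize}
By Corollary \ref{brown}, $4\Arf(\Phi)\equiv\pm1\pm1\pmod8$. The right-hand side is never $4$, so $\Arf(\Phi)=0$. $\square$

\section{Case of circle actions}

In this section, $G=S^1$ acts continuously and effectively on $X$. We denote by $u$ a generator of $H^2(BG;\Z)$.

\subsection{Exceptional spheres}

\begin{lemme}\label{strata}
The set of points with non-trivial isotropy is a finite union of isolated fixed points and of surfaces of three kinds :
\begin{itemize}
\item orientable surfaces fixed by $G$ ;
\item invariant tori or Klein bottles without fixed points ;
\item invariant spheres, containing two isolated fixed points, and with constant isotropy $\Z/a$ elsewhere.
\end{itemize}
These surfaces meet only at isolated fixed points. The integers $a$ of the spheres through such a point are pairwise coprime.
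\end{lemme}

{\bf Proof :}

There are finitely many isotropy groups (see \cite{Bor}). So $X^G$ is the fixed set of $\Z/p$ for a large prime $p$, and consists of points and orientable surfaces.

Let $y$ have isotropy $\Z/a$, with $a>1$. For each prime power $q>1$ dividing $a$, the component $S_q$ of $X^{\Z/q}$ through $y$ contains an orbit, so it is an invariant surface. If $q$ is odd, $\Z/q$ acts on any other $S_{q'}$ and fixes a curve in it. It then acts trivially on $S_{q'}$, so $S_q=S_{q'}$. For two powers of $2$, one surface is contained in the other, and they are again equal. All the $S_q$ are thus a single surface $S$, fixed by $\Z/a$.

The same argument applies to every point of $S\setminus X^G$, so all these points have the same isotropy. The action of $G/(\Z/a)$ on $S$ is therefore semifree. It is then either a rotation of the sphere, or a free action on a torus or a Klein bottle. The remaining assertions hold because distinct surfaces fixed by the same $\Z/p$ are disjoint. $\square$\\

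A surface of the third kind is called an {\it exceptional sphere} of {\it order} $a$, and its fixed points are its {\it poles}. Let $x$ be an isolated fixed point, and $a_1,\dots,a_n$ the orders of the exceptional spheres through $x$. We put $A_x=a_1\cdots a_n$ and denote by $\Sigma_x$ the Seifert homology sphere $\Sigma(a_1,\dots,a_n)$. There are $n+2$ orbit types near $x$. Thus $(*)$ means that $n\le2$ for all $x$, and in that case $\Sigma_x=S^3$.

\subsection{Computation of the self-intersections}

A closed oriented invariant submanifold $K$, even a wild one, has an equivariant Thom class and a Gysin map. They are defined by duality in the manifolds $X\times_GS^{2N+1}$. Let $e_K\in H^*_G(K;\Z)$ be the restriction of this class to $K$. For an isolated fixed point, write $e_x=m_xu^2$.

\begin{lemme}\label{euler}
We have $m_x=\epsilon_xA_x$ with $\epsilon_x=\pm1$. For a fixed surface $S$, we have $e_S=\pm u+(S\circ S)\,\omega$, where $\omega$ is the positive generator of $H^2(S;\Z)$.
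\end{lemme}

{\bf Proof :}

Take the direct limit, over the invariant neighbourhoods $B$ of $x$, of the exact sequences of the pairs $(B,B\setminus x)$. This gives $\varinjlim H^{2k}_G(B\setminus x;\Z)=\Z/m_x$ for $k\ge2$. The free part has a finite-dimensional quotient, so in high degrees $B\setminus x$ has the equivariant cohomology of its non-free part. The germ of this part is a union of punctured discs, so the limit is also $\bigoplus_i\Z/a_i$. Hence $|m_x|=A_x$.

At a point of a fixed surface $S$, the action on $B\setminus S$ is free. The same argument, applied to $(B,B\setminus S)$, shows that the coefficient of $u$ in $e_S$ is $\pm1$. The other term is obtained by forgetting the action. $\square$\\

Borel's localisation theorem (see \cite{Bor}, \cite{AP}) now gives, for $\alpha\in H^*_G(X;\R)$,
\begin{equation}\label{loc}
\int_X\alpha=\sum_K\int_K\frac{\alpha|_K}{e_K},
\end{equation}
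where $K$ runs over the components of $X^G$. The following relations are classical for smooth actions. We check that they only use cohomology.

\begin{prop}\label{relations}
\begin{enumerate}
\item An exceptional sphere $S$ of order $a$ with poles $x,y$ has $S\circ S=(m_x+m_y)/a^2$. An invariant surface without fixed points has $S\circ S=0$.
\item The sum of the self-intersections of the surfaces fixed by $G$ is $\sum_x1/m_x$.
\item $\sigma(X)=\sum_x\epsilon_x$.
\end{enumerate}
\end{prop}

{\bf Proof :}

1. The Euler class of $x$ in $S$ is $\pm au$. By functoriality of Gysin maps, $e_S|_x\cdot(\pm au)=m_xu^2$. Formula (\ref{loc}) on $S$, applied to $e_S$, gives the first assertion. If $S$ is a torus without fixed points, then $H^2_G(S;\Q)=0$, so $S\circ S=0$. For a Klein bottle, pass to the double cover of an invariant neighbourhood defined by $o$. The action lifts to it after doubling its speed.

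2. Apply (\ref{loc}) to $\alpha=1$.

3. Suppose that $X^G$ is empty. The rational Pontryagin class of $TX$ has an equivariant extension, whose integral vanishes by (\ref{loc}). So $\sigma(X)=0$.

Suppose now that $X^G$ is not empty, and consider the spectral sequence of $X\times_GEG\to BG$ with real coefficients. A fixed point gives a section, and its Thom class extends the top class of $X$. So the rows $0$ and $4$ survive. The only possible differential is $d_2=uD$, where $D$ is a derivation of $H^*(X;\R)$ of degree $-1$.

Put $I=D(H^3)$ and $J=\ker(D|_{H^2})$. For $\alpha\in H^2$ and $\gamma\in H^3$, we have $\alpha\,D\gamma=-(D\alpha)\gamma$. Hence $J=I^\perp\supset I$, and $\sigma(X)$ is the signature of the non-degenerate form on $J/I$.

By localisation, $H=H^{\rm even}(X^G;\R)$ has dimension $2+\dim J/I$. Evaluating the right-hand side of (\ref{loc}) on products, at $u=1$, defines a non-degenerate form on $H$. Its signature is $\sum_x\epsilon_x$, since each fixed surface contributes a hyperbolic plane.

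By (\ref{loc}), the vector $1\in H$ is isotropic and orthogonal to the image of $H^2_G(X;\R)$. Moreover, the form induced on $H^2_G(X;\R)$ is the pull-back of the intersection form by the surjection onto $J$. So $J/I$ embeds isometrically in $1^\perp/\R1$, which has the same dimension. The two signatures are therefore equal. $\square$

\subsection{The Kirby--Siebenmann invariant}

Let $s(b,a)$ denote the Dedekind sum. It is odd in $b$ and depends only on $b$ modulo $a$. For pairwise coprime integers $a_1,\dots,a_n$ with product $A$, set
$$\tau(a_1,\dots,a_n)=-1+\frac1{3A}+\frac{2A}3+\frac13\sum_{i=1}^n\Big(\frac A{a_i^2}-A\Big)-4\sum_{i=1}^ns\Big(\frac A{a_i},a_i\Big).$$
This number is $8$ times the Casson invariant of $\Sigma(a_1,\dots,a_n)$ (see \cite{FMS}, \cite{NW}). For $n\le2$, it vanishes by Dedekind reciprocity. In all cases, $\tau\equiv8\mu(\Sigma(a_1,\dots,a_n))\pmod{16}$.

\begin{theo}\label{circle}
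Let the circle act continuously and effectively on a closed connected oriented $4$-manifold $X$. Then :
$$\KS(X)=\sum_x\mu(\Sigma_x)\in\Z/2,$$
the sum being taken over the isolated fixed points.
\end{theo}

{\bf Proof :}

Write $a_S$ for the order of an exceptional sphere $S$, and $n_S=S\circ S$. Call $S$ even or odd according to the parity of $a_S$. The involution $T=-1\in G$ acts trivially on homology, so $\Sign(T)=\sigma(X)$. Theorem \ref{main} and Proposition \ref{relations} give $8\KS(X)\equiv\Delta\pmod{16}$, where
$$\Delta=\sigma(X)-\sum_x\frac1{m_x}-\sum_{S\ {\rm even}}n_S .$$
Put $\Theta=\sum_x\epsilon_x\tau_x$, where $\tau_x$ is the value of $\tau$ at the orders of the spheres through $x$. It is enough to show that $\Theta+\Delta\equiv0\pmod{16}$.

For a sphere of order $a$ with poles $x,y$, put $b=m_x/a$ and $b'=m_y/a$. These integers are prime to $a$, and $b+b'=an_S$. The two Dedekind sums attached to $S$ occur in $\Theta$ through $s(b,a)+s(b',a)$, which is zero. Using Proposition \ref{relations} again, we obtain
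\begin{equation}\label{sum}
3(\Theta+\Delta)=\sum_x2\Big(m_x-\frac1{m_x}\Big)+\sum_{S\ {\rm odd}}n_S(1-a_S^2)-\sum_{S\ {\rm even}}n_S(2+a_S^2).
\end{equation}
We compute modulo $16$ in the ring of rational numbers with odd denominator. The points with $m_x$ odd contribute $0$ to the first sum. Each point with $m_x$ even is a pole of exactly one even sphere.

If $S$ is odd, then $1-a_S^2$ is divisible by $8$, and $n_S$ has the parity of the number of poles of $S$ at which $m_x$ is even. The map $k\mapsto k^2-1 \bmod 16$ is a homomorphism on the multiplicative monoid of odd integers. So the second sum of (\ref{sum}) is congruent to $\sum_{S\ {\rm even}}(b^2+b'^2-2)$.

The right-hand side of (\ref{sum}) is thus congruent to a sum over the even spheres. With $a=a_S$, $n=n_S$ and $t=bb'$, the term of such a sphere is
$$c_S=2a^2n-\frac{2n}t-n(2+a^2)+b^2+b'^2-2 .$$
Here $b$ and $t$ are odd. So $1/t\equiv t\pmod8$, and $t+1=anb-b^2+1\equiv anb\pmod8$. Since $b^2+b'^2=a^2n^2-2t$, we get
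$$c_S\equiv(n+1)\big(a^2n-2(t+1)\big)\equiv n(n+1)\,a(a-2b)\pmod{16}.$$
Now $n(n+1)$ is even, and $a(a-2b)$ is divisible by $8$ because $a$ is even and $b$ is odd. Hence $c_S\equiv0\pmod{16}$. $\square$

\subsection{Some consequences}

\subsubsection{Schultz's question}

\begin{cor}\label{schultz}
If a closed connected oriented $4$-manifold $X$ has an effective continuous circle action satisfying $(*)$, then $\KS(X)=0$. This applies in particular to actions without isolated fixed points, to semifree actions, and to actions whose finite isotropy orders involve at most two primes. $\square$
\end{cor}

More generally, any oriented counterexample to Schultz's question must contain a fixed point $x$ which lies on at least three exceptional spheres and has $\mu(\Sigma_x)=1$.

\subsubsection{Fintushel's theorem}

\begin{cor}
A closed simply connected $4$-manifold with an effective continuous circle action satisfying $(*)$ is homeomorphic to a connected sum of copies of $S^4$, $\pm\C P^2$ and $S^2\times S^2$.
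\end{cor}

{\bf Proof :}

By \cite{Huck} and \cite{HP}, the intersection form is a sum of unimodular forms of rank $1$ and $2$. It is thus the form of such a connected sum. By Corollary \ref{schultz}, $\KS(X)=0$. We conclude with Freedman's classification (see \cite{FQ}, 10.1). $\square$

\section{Examples}

\subsection{When $b_2(X)=0$}

In this case, hypothesis $(*)$ is not needed.

\begin{prop}
A closed connected oriented $4$-manifold with $b_2(X)=0$ and $\KS(X)=1$ has no non-trivial continuous circle action.
\end{prop}

{\bf Proof :}

After dividing by its kernel, we may assume the action effective. Each surface fixed by $T=-1$ is orientable or contains no fixed point of the circle. In both cases its self-intersection is zero. Since $\Sign(T)=0$, Theorem \ref{main} gives $\KS(X)=0$. $\square$\\

Such manifolds exist. An Enriques surface is homeomorphic to the connected sum of a rational homology sphere and a simply connected manifold (see \cite{HK}). The second summand has an even form of signature $-8$, so both summands have $\KS=1$.

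\subsection{When $b_2(X)>0$}

\begin{prop}
The fake complex projective plane has no effective continuous circle action satisfying $(*)$, and none of its non-trivial involutions satisfies the $G$-signature formula.
\end{prop}

{\bf Proof :}

This manifold has $\KS=1$, and all its homeomorphisms preserve the orientation. Apply Corollary \ref{schultz} and Theorem \ref{main}. $\square$\\

{\bf Remarks :} The right-hand side of Theorem \ref{main} can be non-zero. We have $\tau(3,5,13)=-56$, so $\Sigma(3,5,13)$ has Rokhlin invariant $1$. The involution contained in its circle action is free, and extends smoothly over the plumbing which it bounds. By \cite{KV2}, it also extends over a contractible manifold, with one fixed point. The union of these two pieces is a closed manifold with an involution and with $\KS=1$.

The relations of Proposition \ref{relations} are not enough to remove $(*)$ from Corollary \ref{schultz}. Consider three points with $m_x=6,\,30,\,-5$. Join the first two by spheres of orders $2$ and $3$, and the last two by a sphere of order $5$. These data satisfy the relations with $\sigma=1$ and self-intersections $9$, $4$ and $1$. They give $\sigma-F\circ F=-8$, in agreement with $\mu(\Sigma(2,3,5))=1$. We do not know whether they are realised by a circle action on the fake projective plane.

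\begin{thebibliography}{99}

\bibitem{AP} C. Allday, V. Puppe, {\it Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.

\bibitem{Arn} V. I. Arnol'd, On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms, {\it Funct. Anal. Appl.} 5 (1971).

\bibitem{BM} H. Bass, M. P. Murthy, Grothendieck groups and Picard groups of abelian group rings, {\it Ann. of Math.} 86 (1967).

\bibitem{Bor} A. Borel et al., {\it Seminar on transformation groups}, Ann. of Math. Studies 46, 1960.

\bibitem{Bre} G. E. Bredon, {\it Sheaf theory}, second edition, Springer, 1997.

\bibitem{Dav} R. J. Daverman, {\it Decompositions of manifolds}, Academic Press, 1986.

\bibitem{DV} R. J. Daverman, G. A. Venema, {\it Embeddings in manifolds}, Amer. Math. Soc., 2009.

\bibitem{Edm} A. L. Edmonds, A survey of group actions on $4$-manifolds, arXiv:0907.0454.

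\bibitem{Eps} D. B. A. Epstein, The degree of a map, {\it Proc. London Math. Soc.} 16 (1966).

\bibitem{Fin} R. Fintushel, Classification of circle actions on $4$-manifolds, {\it Trans. Amer. Math. Soc.} 242 (1978).

\bibitem{FK} M. Freedman, R. Kirby, A geometric proof of Rochlin's theorem, {\it Proc. Sympos. Pure Math.} 32 (1978).

\bibitem{FQ} M. Freedman, F. Quinn, {\it Topology of $4$-manifolds}, Princeton Univ. Press, 1990.

\bibitem{FMS} S. Fukuhara, Y. Matsumoto, K. Sakamoto, Casson's invariant of Seifert homology $3$-spheres, {\it Math. Ann.} 287 (1990).

\bibitem{HK} I. Hambleton, M. Kreck, Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds, {\it J. Reine Angew. Math.} 444 (1993).

\bibitem{Huck} W. Huck, A note on circle actions on $4$-manifolds, {\it Manuscripta Math.} 87 (1995).

\bibitem{HP} W. Huck, V. Puppe, Circle actions on $4$-manifolds II, {\it Arch. Math.} 71 (1998).

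\bibitem{HTWW} B. Hughes, L. Taylor, S. Weinberger, B. Williams, Neighborhoods in stratified spaces with two strata, {\it Topology} 39 (2000).

\bibitem{Kaw} A. Kawauchi, Rochlin invariant and $\alpha$-invariant, in {\it Four-manifold theory}, Contemp. Math. 35, 1984.

\bibitem{KS} R. Kirby, L. Siebenmann, {\it Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem{KT} R. Kirby, L. Taylor, $Pin$ structures on low-dimensional manifolds, in {\it Geometry of low-dimensional manifolds 2}, London Math. Soc. Lecture Notes 151, 1990.

\bibitem{KwS} S. Kwasik, R. Schultz, Pseudofree group actions on $S^4$, {\it Amer. J. Math.} 112 (1990).

\bibitem{KV1} S. Kwasik, P. Vogel, Asymmetric four-dimensional manifolds, {\it Duke Math. J.} 53 (1986).

\bibitem{KV2} S. Kwasik, P. Vogel, Non-locally smoothable topological symmetries of four-manifolds, {\it Duke Math. J.} 53 (1986).

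\bibitem{NW} W. Neumann, J. Wahl, Casson invariant of links of singularities, {\it Comment. Math. Helv.} 65 (1990).

\bibitem{Nov} S. P. Novikov, On manifolds with free abelian fundamental group and their application, {\it Izv. Akad. Nauk SSSR} 30 (1966).

\bibitem{Oli} R. Oliver, A proof of the Conner conjecture, {\it Ann. of Math.} 103 (1976).

\bibitem{Q1} F. Quinn, An obstruction to the resolution of homology manifolds, {\it Michigan Math. J.} 34 (1987).

\bibitem{Q2} F. Quinn, Homotopically stratified sets, {\it J. Amer. Math. Soc.} 1 (1988).

\bibitem{Rokh} V. A. Rokhlin, Proof of Gudkov's hypothesis, {\it Funct. Anal. Appl.} 6 (1972).

\bibitem{Sie} L. Siebenmann, {\it The obstruction to finding a boundary for an open manifold of dimension greater than five}, thesis, Princeton, 1965.

\bibitem{Wall} C. T. C. Wall, {\it Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

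\end{thebibliography}

\end{document}
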